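\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{rmk}[equation]{Remark}

\newcommand{\G}{\Gamma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bH}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fJ}{\mathfrak J}
\newcommand{\e}{\epsilon}
\newcommand{\nz}[1]{\|#1\|_{\Z}}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\hol}{hol}
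\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Birch's theorem and primes for thin orbits]
{Birch's theorem and primes for thin orbits of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cO\subset\Z^{n+1}$ be an orbit of a Zariski dense, geometrically finite group of integer matrices in $\SO(n,1)$ with critical exponent $\delta$. Let $F_1,\dots,F_r$ be integer polynomials of degrees between $2$ and $d$, with Birch rank at least $C(d,r)(n-\delta)$. We prove a Hardy--Littlewood formula for the number of points of $\cO$ on each level set of $(F_1,\dots,F_r)$. It gives the Bateman--Horn asymptotic for the number of points of $\cO$ at which all $F_j$ are prime, and a local-global principle which holds for every large integer. The linear dependence on $n-\delta$ in the formula is best possible.

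The main new tool is a bound $X^{n-z/30n}$ for the number of elements of norm at most $X$ that a discrete subgroup of $\SO(n,1)$ can have on a subvariety of codimension $z$. We derive it from the fast decay of matrix coefficients of $K$-types with long highest weight.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $Q$ be an integral quadratic form of signature $(n,1)$, and let $G=\SO_Q(\R)^\circ$ act on column vectors. Unless we say otherwise, $\G$ is a torsion-free, geometrically finite, Zariski dense subgroup of $G\cap\SL_{n+1}(\Z)$. Its critical exponent satisfies $\delta\le n-1$. Equality holds only for lattices, and in all other cases $\G$ is called {\it thin}. We fix a non-zero $w_0\in\Z^{n+1}$ and put $\cO:=\G w_0$.

Given integer polynomials $F_1,\dots,F_r$, call $x\in\cO$ a {\it prime point} if $|F_j(x)|$ is prime for every $j$. Bourgain, Gamburd and Sarnak \cite{BGS} conjectured that prime points are Zariski dense, under the natural irreducibility and congruence conditions. Assuming a uniform spectral gap, Mohammadi and Oh \cite{MO} showed that there are $O(T^\delta/(\log T)^r)$ prime points of norm at most $T$, and they gave a lower bound of the same order for almost primes. The spectral side of their work has since been carried much further. Kelmer, Khalil and Sarkar \cite{KKS} proved their spectral gap conjecture, and Sarkar \cite{Sa} proved uniform exponential mixing for congruence covers. But because of the parity barrier, no spectral gap will make the sieve produce primes.

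The purpose of this paper is to obtain the asymptotic formula for prime points when the $F_j$ are nonlinear and have large rank compared with $n-\delta$. In fact we count the points of $\cO$ on every level set of $F=(F_1,\dots,F_r)$, as Birch \cite{Bi} did for the points of $\Z^{n+1}$.

We assume that $F_j$ has degree $d_j$ with $2\le d_j\le d$. We write $f_j$ for its leading form, and put $f=(f_1,\dots,f_r)$ and $D=d_1+\dots+d_r$.

\begin{dfn}\label{rank}
The {\it Birch rank} $B(P)$ of a form $P$ of degree at least $2$ is the codimension in $\C^{n+1}$ of $\Sing(P):=\{x:dP_x=0\}$. In particular $B(0)=0$. We define $\rho=\rho(F)$ to be the minimum of $B(P)$, where $P$ runs over the non-trivial complex linear combinations of members of the list $Q,f_1,\dots,f_r$ that have a common degree.
\end{dfn}

For example, $\rho(F)=n+1$ if $F$ is a single non-singular form of degree at least $3$. Apart from Theorem \ref{sub}, all theorems in this introduction are proved under the hypothesis
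\begin{equation}\label{hyp}
\rho(F)\ge C_0\cdot(n-\delta),
\end{equation}
where $C_0=C_0(d,r)$ is a computable constant which depends {\it only} on $d$ and $r$.

\subsection{Matrix coefficients and counting on subvarieties}
We start with the key ingredient, which concerns arbitrary discrete groups.

\begin{thm}\label{sub}
Let $n\ge6$, let $\G<G$ be any discrete subgroup, and let $Z\subset\SO_Q(\C)$ be a Zariski closed subset of codimension at least $z$. Then for all $X\ge1$ and $g_0\in G$,
$$\#\{\gamma\in\G\cap Zg_0:\|\gamma\|\le X\}\ll X^{\,n-z/(30n)},$$
with the implied constant independent of $X$ and $g_0$.
\end{thm}

The subgroups $\SO(n-j,1)$ show that $z/n$ is the right order of magnitude for the saving. Gorodnik and Nevo \cite{GN} used the spectral gap to get a power saving on subvarieties of arithmetic groups. For us it is essential that the saving in the exponent is {\it large}. Our source for it is Hirai's classification \cite{Hi} of the unitary dual of $G$. In \cite{MO} this classification is used to exclude non-spherical complementary series with parameter above $n-2$. We use its full strength: a $K$-type whose highest weight has $\ell+1$ non-zero entries does not occur for parameters above $n-1-\ell$.

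\subsection{Exponential sums over $\cO$}
Write $e(t)=e^{2\pi it}$, and let $\nz{\cdot}$ be the distance to the nearest integer (or integer vector, in the maximum norm). Fix a real-valued $W\in C_c^\infty(\R^{n+1}-\{0\})$. For $T\ge1$ and $\theta\in(\R/\Z)^r$, set
\begin{align*}
S_T(\theta)&:=\sum_{x\in\cO}W(x/T)\,e(\theta\cdot F(x)),\\
H_T(\theta)&:=\min_{q\in\mathbb N}\max\big(q,\,T^{d_1}\nz{q\theta_1},\dots,T^{d_r}\nz{q\theta_r}\big).
\end{align*}

\begin{thm}\label{exp}
Uniformly in $T$ and $\theta$, we have $S_T(\theta)\ll T^\delta H_T(\theta)^{-r-2}$.
\end{thm}

The circle method was brought to thin orbits by Bourgain and Kontorovich \cite{BK1}. From them we take the idea of cutting an orbit point into two factors, applying the Cauchy--Schwarz inequality, and then letting one factor run over all integer vectors. For nonlinear $F$ this produces Weyl sums for the polynomials $F\circ\gamma-F\circ\gamma'$. These sums are very small unless $\gamma\gamma'^{-1}$ preserves a combination of the $f_j$ up to a form of low rank. We show that such approximate symmetries form a subvariety of codimension $\gg\rho n$. Theorem \ref{sub} then saves an exponent $\gg\rho$, which pays for the exponent $O(n-\delta)$ lost on leaving the orbit.

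\subsection{Counting on level sets}
By a theorem of Oh and Shah \cite{OS}, recalled in section \ref{s:level}, there is a non-zero measure $\mu_\infty$ on the cone $\{Q=0\}$ such that $T^{-\delta}\sum_{x\in\cO}W(x/T)\to\mu_\infty(W)$. Let $\overline\cO$ be the closure of $\cO$ in $\hat\Z^{n+1}$, and let $\mu_{\rm f}$ be its $\G$-invariant probability measure.

\begin{thm}\label{level}
The measure $F_*\mu_{\rm f}$ has a continuous density $\fS$ with respect to the Haar probability measure of $\hat\Z^r$, and $f_*(W\mu_\infty)$ has a continuous density $\fJ_W$ on $\R^r$. As $T\to\infty$, uniformly in $m\in\Z^r$,
$$\sum_{x\in\cO,\;F(x)=m}W(x/T)=\Big(\fS(m)\,\fJ_W\big(\tfrac{m_1}{T^{d_1}},\dots,\tfrac{m_r}{T^{d_r}}\big)+o(1)\Big)T^{\delta-D}.$$
\end{thm}

We call $m\in\hat\Z^r$ {\it admissible} if $m\in F(\overline\cO)$. Equivalently, the congruence $F(x)\equiv m\pmod q$ has a solution $x\in\cO$ for every $q$.

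\begin{thm}[Local-global principle]\label{lg}
The function $\fS$ vanishes off the set of admissible $m$, and is bounded below by a positive constant on that set.

If $r=1$ and $f_1$ is positive at some point of $\supp\mu_\infty$, then every sufficiently large admissible integer $m$ is equal to $F_1(x)$ for $\gg m^{\delta/d_1-1}$ points $x\in\cO$.
\end{thm}

The closest earlier results on thin orbits concern linear forms. Those of \cite{BK1}, \cite{BK2} and \cite{FSZ} represent almost all admissible integers. Kontorovich \cite{Ko} represents all large ones for Soddy packings, by means of a congruence group of smaller dimension inside $\G$. For the continued fraction semigroup, see the work of Shkredov \cite{Sh} and Zhang \cite{Zh} on Zaremba's conjecture. Our proof needs no special subgroup of $\G$, and it does not use expansion.

\begin{rmk}\label{sharp}
The right side of \eqref{hyp} cannot be replaced by a function that is $o(n-\delta)$ in Theorem \ref{level}. To see this, let $Q=x_1^2+\dots+x_n^2-x_{n+1}^2$ and $F=\sum_{i\le j}x_ix_{j+i}$ with $3j\le n$, so that $\rho=2j$. The form $F$ vanishes on $V=\{x_1=\dots=x_j=0\}$. Combine a torsion-free integral lattice in the orthogonal group of $V$ with a Zariski dense Schottky group whose generators are high powers. Klein's combination theorem gives a group $\G$ with $n-j-1\le\delta<n-j$. If $w_0$ is the last basis vector, then $\cO$ contains $\gg T^{n-j-1}$ zeros of $F$ of norm $\asymp T$, which is far more than $T^{\delta-2}$.

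Linear forms are excluded for a similar reason. If a thin group contains a lattice in $\SO(n-1,1)$, then a single affine hyperplane can carry $\gg T^{n-2}$ orbit points, which is more than $T^{\delta-1}$.
\end{rmk}

\subsection{Application to primes}
Let $\cO_q$ be the image of $\cO$ modulo $q$. Letting $q$ tend to infinity through the factorials, define
$$\mathfrak c:=\lim_q\Big(\frac q{\varphi(q)}\Big)^r\,\frac{\#\{x\in\cO_q:\gcd(F_1(x)\cdots F_r(x),q)=1\}}{\#\cO_q}.$$

\begin{thm}[Asymptotic formula for primes]\label{primes}
The limit $\mathfrak c$ exists, and for any norm on $\R^{n+1}$, as $T\to\infty$,
$$\frac{\#\{x\in\cO:\|x\|\le T,\ x\text{ is a prime point}\}}{\#\{x\in\cO:\|x\|\le T\}}=\frac{\mathfrak c+o(1)}{d_1\cdots d_r\,(\log T)^r}.$$
We have $\mathfrak c>0$ if and only if for every $q$ there is $x\in\cO$ with $F_1(x)\cdots F_r(x)$ coprime to $q$. In that case the prime points are Zariski dense in the quadric $\{Q=Q(w_0)\}$.
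\end{thm}

The last assertion is the conclusion predicted in \cite{BGS}. Instances of that conjecture for lattices were proved in \cite{NS} and \cite{HN}. With $\Z^{n+1}$ in place of $\cO$, the Bateman--Horn formula for polynomials of large Birch rank is due to Destagnol and Sofos \cite{DS}. Taking $c_d=1/C_0(d,1)$ gives a concrete special case.

\begin{cor}
For every $d\ge3$ there is $c_d>0$ with the following property. If $\delta\ge(1-c_d)n$, then Theorems \ref{level}, \ref{lg} and \ref{primes} hold for every non-singular integral form of degree $d$ and every non-zero orbit of $\G$ in $\Z^{n+1}$.
\end{cor}

Thin groups with $n-\delta\le2$ exist in every dimension. Examples come from the superintegral sphere packings of Kapovich and Kontorovich \cite{KK}; see also McMullen's construction in \cite{Ma}. For these groups \eqref{hyp} holds as soon as $\rho\ge2C_0$. On the other hand, \eqref{hyp} forces $n$ to be large, so we prove nothing about Apollonian circle packings. We also give no rate for the error terms in Theorems \ref{level} and \ref{primes}.

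\medskip
Section \ref{s:mc} contains the proof of Theorem \ref{sub}. In section \ref{s:sym} we bound the dimension of the set of approximate symmetries. Section \ref{s:geo} gives upper bounds for orbit points in small boxes and residue classes; this is where cusps are dealt with. Section \ref{s:weyl} supplies a uniform version of Birch's estimate for Weyl sums. These four inputs are combined in section \ref{s:exp} to prove Theorem \ref{exp}. Theorems \ref{level} and \ref{lg} follow in section \ref{s:level}, and Theorem \ref{primes} in section \ref{s:primes}.

\section{Matrix coefficients and subvarieties}\label{s:mc}
\subsection{Notation}
Put $s:=n+1$, and let $(\cdot,\cdot)$ be the symmetric bilinear form with $(x,x)=Q(x)$. We realize $\bH^n$ as one sheet of $\{Q=-1\}$. Each $p\in\bH^n$ defines a Euclidean norm by
$$|x|_p^2:=Q(x)+2(x,p)^2,$$
and $|gx|_{gp}=|x|_p$ for $g\in G$. For a unit speed geodesic $p_t$, there are linear coordinates $x=(u,y,v)\in\R\times\R^{n-1}\times\R$ in which
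\begin{equation}\label{coord}
Q(x)=|y|^2-2uv,\qquad |x|_{p_t}^2=e^{-2t}u^2+|y|^2+e^{2t}v^2 .
\end{equation}
In particular $|x|_{p'}\le e^{\dist(p,p')}|x|_p$. Fix $o\in\bH^n$, with stabilizer $K\simeq\SO(n)$, and write $|x|=|x|_o$. The operator norm of $g\in G$ is $\|g\|=e^{\dist(o,go)}$.

Implied constants may depend on $Q,\G,w_0,F,W$, and hence on $n$. It is only in exponents that the dependence on $n$ matters.

\subsection{Decay for long $K$-types}
For an irreducible representation $\tau$ of a compact special orthogonal group, let $\ell(\tau)$ be the number of non-zero entries of its highest weight $(\tau_1,\tau_2,\dots)$. We use two known results.

\begin{itemize}
\item[(a)] Every non-tempered irreducible unitary representation of $G$ is the Langlands quotient of a principal series with parameters $\upsilon\in\widehat{\SO}(n-1)$ and $\frac{n-1}2<\sigma\le n-1-\ell(\upsilon)$. Here $\sigma$ is normalized so that the $K$-finite matrix coefficients are $O(\|g\|^{\sigma-n+1})$. See \cite{Hi} and \cite{Th}, or the summaries in \cite[\S3]{MO} and \cite[\S2]{KKS}. The endpoints of the complementary series are included.
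\item[(b)] Let $k\in\mathbb N$, and let $\pi$ be an irreducible unitary representation whose $K$-finite matrix coefficients lie in $L^{2k+\e}(G)$ for all $\e>0$. Then for $K$-finite unit vectors $v,w$,
$$|\langle\pi(g)v,w\rangle|\le\big(\dim\langle Kv\rangle\dim\langle Kw\rangle\big)^{1/2}\,\Xi(g)^{1/k}$$
by \cite{CHH}. The Harish-Chandra function satisfies $\Xi(g)\ll\|g\|^{-(n-1)/3}$.
\end{itemize}

\begin{lem}\label{decay}
Let $\pi$ be a unitary representation of $G$, let $\tau\in\hat K$, and let $v,w$ lie in the $\tau$-isotypic subspace. Then
$$|\langle\pi(g)v,w\rangle|\ll(\dim\tau)^2\,\|g\|^{-(\ell(\tau)-1)/3}\,\|v\|\,\|w\|,$$
with the implied constant depending only on $n$.
\end{lem}
\begin{proof}
We may assume that $\ell:=\ell(\tau)-1\ge1$. By direct integral decomposition and the Cauchy--Schwarz inequality, we may also assume that $\pi$ is irreducible and contains $\tau$. Note that $\ell<(n-1)/2$.

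Suppose that $\pi$ is non-tempered, with parameters $(\upsilon,\sigma)$. By Frobenius reciprocity, $\upsilon$ occurs in the restriction of $\tau$. The interlacing rule for highest weights gives $\ell(\upsilon)\ge\ell$. So by (a), the $K$-finite matrix coefficients are $O(\|g\|^{-\ell})$, and they lie in $L^{(n-1)/\ell+\e}(G)$. This integrability also holds when $\pi$ is tempered. Now apply (b) with $k=\lceil\frac{n-1}{2\ell}\rceil\le\frac{n-1}\ell$, and use $\dim\langle Kv\rangle\le(\dim\tau)^2$.
\end{proof}

\subsection{Proof of Theorem \ref{sub}}
Write the Cartan decomposition of $g\in G$ as $g=b\cdot\hol(g)$, with $b\in\exp\mathfrak p$ and $\hol(g)\in K$. The Haar measure is $dg=db\,dk$, where $db$ is the volume on $\exp\mathfrak p\simeq\bH^n$. Each $b\in\exp\mathfrak p$ fixes a subspace of codimension $2$. Hence
\begin{equation}\label{two}
\rank(b-I)\le2\quad\text{and}\quad\rank(g-\hol(g))\le2 .
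\end{equation}
This allows us to replace $Z$ by a subset of $K$. Let $Z^\sharp$ be the intersection of $K$ with the Zariski closure of $Z+\{\text{matrices of rank}\le8\}$. It is a real algebraic set of dimension at most $\dim Z+16s$. Since $\dim K=\dim G-n$, its codimension in $K$ is at least $z-17s$.

Give $K$ a bi-invariant metric, and put
$$J:=\lfloor X^{1/(15n)}\rfloor,\qquad\e:=J^{-1/2},\qquad k_0:=\hol(g_0).$$
Let $\phi_1$ be the characteristic function of $\{k\in K:\dist(k^{-1},Z^\sharp k_0)\le\e\}$. A compact real algebraic set of dimension $m$ is covered by $O(\e^{-m})$ balls of radius $\e$ (see \cite{Won}). Therefore, uniformly in $g_0$,
\begin{equation}\label{tube}
\|\phi_1\|_1\ll\e^{z-17s}.
\end{equation}
Let $\phi_2(k):=c_J(n+\operatorname{tr}k)^J\ge0$, where the trace is taken in $\SO(n)$ and $c_J$ is chosen so that $\|\phi_2\|_1=1$. The trace has a unique maximum, at the identity, and this maximum is non-degenerate. So $\phi_2$ has mass $\gg1$ on the $\e$-ball about the identity. Being a polynomial of degree $J$ in the matrix entries, $\phi_2$ involves only types $\tau$ with $\tau_1\le J$.

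Let $\Omega:=\{g\in G:\dist(o,go)\le1\}$. For $\phi\in L^2(K)$, put
$$\tilde\phi(g):=1_\Omega(g)\,\phi(\hol(g)),\qquad\phi^\G(g):=\sum_{\gamma\in\G}\tilde\phi(\gamma g).$$
The map $\phi\mapsto\phi^\G$ is a bounded operator $L^2(K)\to L^2(\G\backslash G)$, and it commutes with right translation by $K$. Let $\pi$ be the right regular representation on $L^2(\G\backslash G)$, and let $\mathcal B:=\{b\in\exp\mathfrak p:\|b\|\le e^2X\}$. We consider
$$\mathcal I:=\int_{\mathcal B}\langle\pi(b)\phi_1^\G,\phi_2^\G\rangle\,db=\sum_{\gamma\in\G}\int_\Omega\int_{\mathcal B}\tilde\phi_1(\gamma^{-1}gb)\,\phi_2(\hol(g))\,db\,dg .$$

{\it Lower bound.} All terms in the last sum are non-negative. Let $\gamma\in Zg_0$ with $\|\gamma\|\le X$, and let $g\in\Omega$ be such that $k=\hol(g)$ is within $\e$ of the identity. The elements $b\in\exp\mathfrak p$ with $\gamma^{-1}gb\in\Omega$ form a unit ball of $\bH^n$, which is contained in $\mathcal B$. For such $b$, put $k_1=\hol(\gamma^{-1}gb)$. Three applications of \eqref{two} give $\rank(k_1-\gamma^{-1}k)\le6$, that is, $\rank(kk_1^{-1}-\gamma)\le6$. A fourth gives
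$$\rank(kk_1^{-1}k_0^{-1}-\gamma g_0^{-1})\le8 .$$
Hence $kk_1^{-1}\in Z^\sharp k_0$, and so $\phi_1(k_1)=1$. Thus $\gamma$ contributes $\gg1$ to $\mathcal I$, and the number to be estimated is $O(\mathcal I)$.

{\it Upper bound.} The operator $\int_{\mathcal B}\pi(b)\,db$ commutes with $\pi(K)$, so it preserves each isotypic subspace. The $\tau$-component of $\phi_i$ has $L^2$-norm at most $\dim\tau\cdot\|\phi_i\|_1$. Lemma \ref{decay} therefore gives
$$\mathcal I\ll\|\phi_1\|_1\,X^{n-2/3}\sum_{\tau_1\le J}(\dim\tau)^4X^{-\ell(\tau)/3}.$$
At most $(2J+1)^\ell$ of these $\tau$ have $\ell(\tau)=\ell$. For each of them, at most $n\ell$ factors in Weyl's dimension formula differ from $1$, and each factor is at most $5J$. So the sum is $\ll\sum_{\ell\le n/2}(J^{5n}X^{-1/3})^\ell\ll1$. By \eqref{tube},
$$\mathcal I\ll X^{n-2/3-(z-17s)/(30n)}\le X^{n-z/(30n)},$$
because $17s\le20n$ for $n\ge6$.\qed

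\section{Approximate symmetries of forms}\label{s:sym}
Since $\Sing(P)$ is a cone, the affine dimension theorem gives
\begin{equation}\label{subadd}
B(P+P')\le B(P)+B(P')
\end{equation}
for forms of the same degree. By semicontinuity of fiber dimension, the condition $B(P)\le R$ is Zariski closed in $P$.

\begin{prop}\label{sym}
Suppose that $\rho\ge8$, and put $R=\rho/20$. Let $Z$ be the set of $g\in\SO_Q(\C)$ such that $B(P\circ g-P)\le R$ for some non-trivial linear combination $P$ of forms $f_j$ of a common degree. Then $Z$ is Zariski closed, and $\codim Z\ge\rho s/64-r$.
\end{prop}
\begin{proof}
Up to scalars, the combinations $P$ are parametrized by finitely many projective spaces of dimension less than $r$. So $Z$ is closed, and it suffices to show that for each fixed $P$ the set $Z_P=\{g:B(P\circ g-P)\le R\}$ has codimension at least $\rho s/64$.

Let $\mathfrak g=\mathfrak{so}_Q(\C)$. Take a smooth point $g$ of a component of $Z_P$, and write the tangent space there as $g\mathfrak t$ with $\mathfrak t\subset\mathfrak g$. Put $P_1=P\circ g$. Define $\nabla(x)\in\C^s$ by $d(P_1)_x=(\nabla(x),\cdot)$, and for $X\in\mathfrak g$ put
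$$P_X(x):=(\nabla(x),Xx).$$
If $X\in\mathfrak t$, then $P_X$ is the limit of $(P\circ g_t-P\circ g)/t$ along a curve $g_t$ in $Z_P$. By \eqref{subadd} and closedness,
\begin{equation}\label{tang}
B(P_X)\le2R\qquad\text{for all }X\in\mathfrak t .
\end{equation}

Let $m=\lfloor\rho/8\rfloor$. For $\mathbf x=(x_1,\dots,x_m)\in(\C^s)^m$, let $t(\mathbf x)$ be the dimension of the span of the $\nabla(x_i)$ modulo the span of the $x_i$. Let $\Sigma:=\{\mathbf x:t(\mathbf x)<m/2\}$.

\smallskip
{\it Claim 1: $\codim\Sigma>2Rm$.} For any $\lambda\in\C$, every fiber of the map $x\mapsto\nabla(x)-\lambda x$ has dimension at most $s-\rho$. Indeed, the asymptotic cone of a fiber lies in $\Sing(P_1)$ if $\deg P\ge3$, and in $\Sing(P_1-\lambda Q/2)$ if $\deg P=2$. Since $g$ preserves $Q$, Definition \ref{rank} applies in both cases. Hence, for any subspace $V$ with $\dim V\le2m$, the set of $x$ such that $x$ and $\nabla(x)$ are linearly dependent modulo $V$ has codimension at least $\rho-2m-1\ge\rho/2$.

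Call an index $i$ degenerate if $x_i$ and $\nabla(x_i)$ are dependent modulo the span of the $x_j$ and $\nabla(x_j)$ with $j<i$. If $k$ indices are degenerate, then $t(\mathbf x)\ge2(m-k)-m$. So $k>m/4$ on $\Sigma$. Choosing $x_1,\dots,x_m$ in turn, we get $\codim\Sigma\ge m\rho/8>2Rm$.

\smallskip
{\it Claim 2: for $\mathbf x\notin\Sigma$, the linear space
$$\mathfrak a(\mathbf x):=\{X\in\mathfrak g:x_1,\dots,x_m\in\Sing(P_X)\}$$
has codimension at least $m(s-2m)/2$ in $\mathfrak g$.} Let $t=t(\mathbf x)\ge m/2$. After renumbering, $\nabla(x_1),\dots,\nabla(x_t)$ are independent modulo the span of all the $x_i$. Choose $u_1,\dots,u_t$ orthogonal to all the $x_i$, with $(u_a,\nabla(x_b))=\delta_{ab}$ for $a,b\le t$. Let $U$ be the span of all the $x_i$ and $\nabla(x_i)$. For $y_1,\dots,y_t\in U^\perp$, put
$$X=\sum_{a\le t}\big((u_a,\cdot)\,y_a-(y_a,\cdot)\,u_a\big)\in\mathfrak g .$$
Then $Xx_b=0$ and $X\nabla(x_b)=y_b$ for $b\le t$. Consequently
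$$d(P_X)_{x_b}=(\nabla(x_b),X\,\cdot)=-(y_b,\cdot).$$
So these $X$ form a space of dimension at least $t(s-2m)$ which meets $\mathfrak a(\mathbf x)$ only in $0$. This proves the claim.

\smallskip
Now consider the set of pairs $(X,\mathbf x)$ with $X\in\mathfrak t$ and $\mathbf x\in\Sing(P_X)^m-\Sigma$. By \eqref{tang} and Claim 1, its dimension is at least $\dim\mathfrak t+m(s-2R)$. By Claim 2, its dimension is at most $ms+\dim\mathfrak g-m(s-2m)/2$. Since $\rho\le s$ and $m\ge\rho/16$, we conclude that
$$\dim\mathfrak g-\dim\mathfrak t\ge m\Big(\frac{s-2m}2-2R\Big)\ge m\Big(\frac{3s}8-\frac s{10}\Big)\ge\frac{\rho s}{64}.\qedhere$$
\end{proof}

\section{Orbit points in boxes and residue classes}\label{s:geo}
From now on we put
$$\kappa:=n-\delta\ge1$$
and assume \eqref{hyp} with $C_0$ large. Since $\rho\le n+1$, this makes $n$ as large as we wish in terms of $d$ and $r$, and it gives $\kappa\le n/4$. In particular $\delta>\frac{n-1}2>1$.

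\subsection{The convex hull}
Let $\cC\subset\bH^n$ be the convex hull of the limit set of $\G$. We recall the standard description of $\cC$ for geometrically finite groups \cite{Bo}. There is a $\G$-invariant family of disjoint open horoballs such that $\G$ acts cocompactly on the part $\cC_0$ of $\cC$ outside them. We take $o\in\cC_0$. For $p$ in one of the horoballs, let $h(p)$ be the distance from $p$ to its boundary, and let $h=0$ on $\cC_0$. Then
\begin{equation}\label{depth}
h(p)\le\dist(p,\G o)\le h(p)+O(1)\qquad(p\in\cC).
\end{equation}

Sullivan \cite{Su} showed that $\#\{\gamma\in\G:\dist(o,\gamma o)\le t\}\ll e^{\delta t}$. So for $p\in\cC_0$, the points of $\cC_0$ within distance $t$ of $p$ are covered by $O(e^{\delta t})$ unit balls.

Next let $p$ have depth $h\ge0$ in a closed horoball. The points of that horoball which are within distance $t$ of $p$ and have depth in $[j,j+1]$ are covered by
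\begin{equation}\label{horo}
O\big(e^{(n-1)(t+h-j)/2}\big)
\end{equation}
unit balls, and there are no such points unless $|h-j|\le t+1$. Indeed, in the upper half space model with $p=(0,e^h)$, they have height $\asymp e^j$ and horizontal coordinate $O(e^{(t+h+j)/2})$.

The next lemma is in the spirit of the cusp estimates of Stratmann and Velani \cite{SV}.

\begin{lem}\label{net}
Uniformly over $1$-separated sets $\cN\subset\cC$ and over $t,j\ge0$, we have:
\begin{enumerate}
\item for $p\in\cC_0$, \ $\#\{p'\in\cN:\dist(p,p')\le t,\ h(p')\ge j\}\ll e^{\delta(t-j)}$;
\item for $p\in\cC$, \ $\sum_{p'\in\cN,\ \dist(p,p')\le t}e^{h(p')}\ll e^{\delta t+\kappa h(p)}$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The points with $h(p')=0$ are counted by Sullivan's bound. So it suffices to count those with $j<h(p')\le j+1$ for an integer $j\ge0$, and then to sum over $j$. The segment $[p,p']$ enters the horoball containing $p'$ at a point $p_1\in\cC_0$. We have $u\le\dist(p_1,p')<u+1$ for some integer $u\ge j$. Given $u$, the points $p_1$ lie in $O(e^{\delta(t-u)})$ unit balls, and each unit ball meets $O(1)$ horoballs. By \eqref{horo}, the count is
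$$\ll\sum_{u\ge j}e^{\delta(t-u)}e^{(n-1)(u-j)/2}\ll e^{\delta(t-j)}.$$

(2) For $p\in\cC_0$ this follows from (1), as $\delta>1$. Let $p$ have depth $h>0$ in a horoball $\mathcal H$. If $p'\notin\mathcal H$, then $[p,p']$ leaves $\mathcal H$ at a point $p_1\in\cC_0$, and $u\le\dist(p,p_1)<u+1$ for some integer $u\ge h-1$. By \eqref{horo} and the case already proved, these $p'$ contribute
$$\ll\sum_{u\ge h-1}e^{(n-1)(u+h)/2}e^{\delta(t-u)}\ll e^{\delta t+(n-1-\delta)h}.$$
The points $p'\in\mathcal H$ contribute $\ll\sum_je^{(n-1)(t+h-j)/2+j}$, where $j\ge\max(0,h-t-1)$. This series is dominated by its first term. That term is $\ll e^{(n-1)t+h}$ if $t\le h$, and it is $\ll e^{(n-1)(t+h)/2}$ if $t>h$. In both cases it is $\ll e^{\delta t+\kappa h}$.
\end{proof}

\subsection{Counting orbit points}
Let $x=\gamma w_0\in\cO$ and $p\in\cC$. The segment $p_t$, $0\le t\le l$, from $p$ to $\gamma o$ lies in $\cC$. We have $|x|_{\gamma o}=|w_0|$, so the coordinates \eqref{coord} of $x$ along this segment satisfy $|y|^2+e^{2l}v^2\le|w_0|^2$. It follows that
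\begin{equation}\label{along}
|x|_{p_t}\le e^{-t}|x|_p+|w_0|\qquad(0\le t\le l).
\end{equation}
This holds whatever the sign of $Q(w_0)$.

\begin{lem}\label{ball}
For $p\in\cC$, $R\ge q\ge1$ and $a\in\Z^s$,
$$\#\{x\in\cO:|x|_p\le R,\ x\equiv a\ (\mathrm{mod}\ q)\}\ll(R/q)^\delta e^{\kappa h(p)}.$$
\end{lem}
\begin{proof}
Let $\cN$ be a maximal $1$-separated subset of $\cC$. Apply \eqref{along} with $t=\min(l,\log(R/q))$. We find that each $x$ being counted satisfies $|x|_{p'}\ll q$ for some $p'\in\cN$ with $\dist(p,p')\le\log(R/q)+1$.

Two points $x$ with the same $p'$ differ by $qz$, where $z\in\Z^s$ and $|z|_{p'}\ll1$. There are $O(e^{h(p')})$ such $z$. To see this, move $p'$ by an element of $\G$ so that $\dist(o,p')\le h(p')+O(1)$. By \eqref{coord}, the region $|z|_{p'}\ll1$ then has one side of length $O(e^{h(p')})$, and its other sides are bounded. The lemma now follows from Lemma \ref{net}(2).
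\end{proof}

\begin{prop}\label{cell}
Let $q,L\ge1$ and $N\ge qL$. Any cube of side $N/L$ in $[-N,N]^s$ contains $\ll(N/qL)^\delta L^\kappa$ points of $\cO$ from a given residue class modulo $q$.
\end{prop}
\begin{proof}
Put $Y=N/L\ge q$. Let $x_0=\gamma w_0$ be a point of $\cO$ in the cube, and put $X=|x_0|$. Let $C_1$ be a large constant. If $X\le C_1Y$, apply Lemma \ref{ball} with $p=o$.

Otherwise, use the coordinates \eqref{coord} along the segment $p_t$ from $o$ to $\gamma o$. The length of this segment is at least $\log(X/|w_0|)$, and the coordinates $y$ and $v$ of $x_0$ are bounded. Hence every $x\in\cO$ in the cube has $|u|\asymp X$ and $|y|\ll Y$. The equation $2uv=|y|^2-Q(w_0)$ then gives $|v|\ll Y^2/X$. So for $t=\log(X/C_1Y)$ we have $|x|_{p_t}\ll Y$. Also $h(p_t)\le t\le\log L+O(1)$. Apply Lemma \ref{ball} with $p=p_t$.
\end{proof}

\section{Weyl sums}\label{s:weyl}
The argument of this section is that of Birch \cite{Bi}. Different degrees are treated one after another, as in \cite{BHB}. We give the proof because we need exponents that are independent of $s$, polynomial dependence on the coefficients, and no loss of $N^\e$.

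\begin{prop}\label{weyl}
There is $C=C(d,r)\ge1$ with the following property. Let $V\in C_c^\infty(\R^s)$ and $N,Y\ge1$, and let $R>r$. Let $P_1,\dots,P_r\in\Z[x_1,\dots,x_s]$ have $\deg P_j\le d_j$ and coefficients of size at most $Y$. Let $P_j^\flat$ be the part of $P_j$ of degree $d_j$. Suppose that every non-trivial complex linear combination of forms $P_j^\flat$ with a common $d_j$ has Birch rank at least $R$. Then for all $\theta\in\R^r$ and $\xi\in\R^s$, one of the following holds:
\begin{enumerate}
\item $N^{-s}\sum_{x\in\Z^s}V(x/N)\,e(\theta\cdot P(x)+\xi\cdot x)\ll Y^{-(R-r)/2^d}$;
\item there is a positive integer $q\le Y^C$ with $\nz{q\theta_j}\le Y^CN^{-d_j}$ for all $j$.
\end{enumerate}
The implied constant depends only on $s,d,r$ and $V$.
\end{prop}
\begin{proof}
We assume that (1) fails with a large implied constant, so in particular $Y$ is large. We prove (2) by downward induction on the degree. Suppose that for some $k\ge2$ and some $a=a(d,r)\ge0$, we have found $q\le Y^a$ with $\nz{q\theta_j}\le Y^aN^{-d_j}$ whenever $d_j>k$. For $k=d$ we may take $q=1$. We must extend this to the $j$ with $d_j=k$, allowing a larger $a$. If there is no such $j$, or if $N\le Y^{2a+2}$, this is trivial. Otherwise put $N_1=N/(qY^{a+1})\ge Y$.

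Split the sum in (1) into residue classes modulo $q$, and split it further by a smooth partition of unity at scale $qN_1$. This gives $O((N/N_1)^s)$ pieces. On each of them $x=x_0+qy$ with $|y|_\infty\le2N_1$. For $d_j>k$, write $\theta_j=a_j/q+\beta_j$ with $|\beta_j|\le Y^aN^{-d_j}$. Then $e(a_jP_j(x)/q)$ is constant on each piece. As a function of $y/N_1$, the phase $\beta_jP_j(x_0+qy)$ has derivatives of order $i\ge1$ of size
$$\ll Y^{a+1}(qN_1/N)^i\le1 .$$
So these phases can be absorbed into the weight. The left side of (1) is therefore $O(|S|)$ for one of the sums
$$S=N_1^{-s}\sum_yV_1(y/N_1)\,e(\phi(y)).$$
Here $V_1$ is supported in $[-2,2]^s$ and has bounded derivatives of each order. The real polynomial $\phi$ has degree at most $k$, and its part of degree $k$ is $q^k\sum_{d_j=k}\theta_jP_j^\flat$.

For $\mathbf h=(h_1,\dots,h_{k-1})$, let $\Psi_j(\mathbf h)\in\Z^s$ be the gradient of the linear polynomial obtained by differencing $P_j^\flat$ along $h_1,\dots,h_{k-1}$. It is multilinear in $\mathbf h$. Put $\Psi=q^k\sum_{d_j=k}\theta_j\Psi_j$. Differencing $k-1$ times and then summing by parts, we get
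$$|S|^{2^{k-1}}\ll N_1^{-(k-1)s}\sum_{|h_i|_\infty\le4N_1}\big(1+N_1\nz{\Psi(\mathbf h)}\big)^{-s-1}.$$
Put $N_2=9N_1$, and cover $(\R/\Z)^s$ by cubes of side $1/(2N_2)$. Fix $h_1,\dots,h_{k-2}$. If two choices of $h_{k-1}$ put $\Psi$ in the same cube, then their difference has $\nz\Psi<1/N_2$. Summing over the cubes gives
$$|S|^{2^{k-1}}\ll N_2^{-(k-1)s}\,\#\{\mathbf h:|h_i|_\infty<N_2,\ \nz{\Psi(\mathbf h)}<1/N_2\}.$$
Davenport's shrinking lemma \cite[Lemma 12.6]{Da}, applied in each variable $h_i$ as in \cite[\S2]{Bi}, says that for $1\le Y\le N_2$ the right side is
\begin{equation}\label{shrink}
\ll Y^{-(k-1)s}\,\#\{\mathbf h:|h_i|_\infty<Y,\ \nz{\Psi(\mathbf h)}<Y^{k-1}N_2^{-k}\}.
\end{equation}

Let $\mathcal V\subset\C^{(k-1)s}$ be the set of $\mathbf h$ for which the vectors $\Psi_j(\mathbf h)$ with $d_j=k$ are linearly dependent. For $c\ne0$, the cone $\{\sum c_j\Psi_j=0\}$ meets the diagonal in a copy of $\Sing(\sum c_jP_j^\flat)$. So it has codimension at least $R$, and $\codim\mathcal V\ge R-r$. The equations of $\mathcal V$ are bounded in number and degree. Hence $\mathcal V$ contains $O(Y^{(k-1)s-R+r})$ integer points with $|h_i|_\infty<Y$, uniformly in the coefficients.

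Since (1) fails, some $\mathbf h$ counted in \eqref{shrink} lies outside $\mathcal V$. The integer matrix with columns $\Psi_j(\mathbf h)$ then has a non-zero maximal minor $\Delta\ll Y^{kr}$. By Cramer's rule, for $d_j=k$,
$$\nz{\Delta q^k\theta_j}\ll Y^{kr+k}N_1^{-k}\le Y^{k(r+2a+2)}N^{-k}.$$
Replacing $q$ by $|\Delta|q^k$ completes the induction step.
\end{proof}

\section{Exponential sums over the orbit}\label{s:exp}
In this section we prove Theorem \ref{exp}. Put $H=H_T(\theta)$, and note that $H\le T^d$. By Lemma \ref{ball} we have $S_T(\theta)\ll T^\delta$, so we may assume that $H$, and hence $T$, is large. Write
\begin{equation}\label{approx}
\theta_j=a_j/q+\beta_j\quad\text{with}\quad q\le H,\quad|\beta_j|\le HT^{-d_j}.
\end{equation}
With $C$ as in Proposition \ref{weyl}, set
$$E=H^{r+2},\quad Y=H^{1/(C+2)},\quad M=Y^{1/(3d)},\quad A=E^{2/n},\quad L=\lceil E^5\rceil.$$
Then $M\le T^{1/3}$, and $E$ and $Y$ are powers of $M$ with exponents depending only on $d$ and $r$. As $n$ is large, we have $A\le M$ and $A^2\le E$. Our goal is the bound $S_T(\theta)\ll T^\delta/E$.

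\subsection{A bilinear decomposition}
Let $\cP$ be a maximal $1$-separated subset of $\{p\in\cC:\dist(o,p)=\log M\}$. By Lemma \ref{net}(1), $\#\cP\ll M^\delta$. If $z=\gamma w_0$ and $W(z/T)\ne0$, then the segment $[o,\gamma o]$ is longer than $\log M$. So by \eqref{along}, there is $p\in\cP$ with
$$|z|_p\le N_0:=C_2T/M,$$
where $C_2\ge1$ is a constant. Fix a smooth function $\chi:\R\to[0,1]$ which equals $1$ on $[0,1]$ and vanishes on $[4,\infty)$. Order $\cP$ arbitrarily, and put
$$\chi_p(z)=\chi(|z|_p^2/N_0^2),\qquad W_p(z)=W(z/T)\,\chi_p(z)\prod_{p'<p}(1-\chi_{p'}(z)).$$
Then $W(z/T)=\sum_{p\in\cP}W_p(z)$ for all $z\in\cO$.

\begin{lem}\label{smooth}
The function $W_p$ is supported in $\{|z|_p\le2N_0\}$. With respect to the norm $|\cdot|_p$, its derivatives of order $i$ are $O_i(N_0^{-i})$. In particular $\|\hat W_p\|_1\ll1$.
\end{lem}
\begin{proof}
Suppose that $W(z/T)\chi_p(z)\ne0$. Let $\xi_p$ be the unit vector on the forward light cone which corresponds to the endpoint of the ray from $o$ through $p$. By \eqref{coord}, $z/|z|$ is within $O(1/M)$ of $\pm\xi_p$. If also $\chi_{p'}(z)\ne0$, then $|\xi_p-\xi_{p'}|\ll1/M$, and hence $\dist(p,p')\ll1$. So only $O(1)$ factors in the product matter, and for these $|\cdot|_{p'}\asymp|\cdot|_p$. The factor $W(z/T)$ satisfies the stated bounds because $|\cdot|\le M|\cdot|_p$. The last assertion follows, since the $L^1$-norm of the Fourier transform is invariant under linear changes of variable.
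\end{proof}

We first discard the points $p$ which lie deep in a cusp. By Lemmas \ref{net}(1) and \ref{ball}, those with $h(p)>\log A$ contribute to $S_T(\theta)$ an amount
$$\ll\sum_{j\ge\lfloor\log A\rfloor}M^\delta e^{-\delta j}\cdot N_0^\delta e^{\kappa j}\ll T^\delta A^{-(\delta-\kappa)}\le T^\delta/E,$$
as $\delta-\kappa\ge n/2$.

Let $\cP_0$ be the set of the remaining $p$. For $p\in\cP_0$, use \eqref{depth} to choose $\gamma_p\in\G$ with $\dist(p,\gamma_po)\le\log A+O(1)$. Then $\|\gamma_p\|\ll AM$, and the map $p\mapsto\gamma_p$ has fibers of size $O(A^n)$. Define
$$V_p(x):=W_p(\gamma_px),\qquad\Phi(x):=\sum_{p\in\cP_0}V_p(x)\,e(\theta\cdot F(\gamma_px)).$$
These functions are supported in $(-N,N)^s$, where $N:=C_3AN_0$ for a constant $C_3\ge1$. Since $\gamma_p\cO=\cO$, we have
\begin{equation}\label{bil}
S_T(\theta)=\sum_{x\in\cO}\Phi(x)+O(T^\delta/E).
\end{equation}

\subsection{From the orbit to all integer vectors}
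Simply enlarging $\cO$ to $\Z^s$ would lose a power of $T$. The next lemma loses only a power of $H$.

\begin{lem}\label{transfer}
We have
$$N^{-\delta}\sum_{x\in\cO}|\Phi(x)|^2\ll E^{17\kappa}N^{-s}\sum_{x\in\Z^s}|\Phi(x)|^2+M^{2\delta}E^{-6}.$$
\end{lem}
\begin{proof}
Since $s-\delta=\kappa+1\le2\kappa$ and $qL\ll E^6$, we have $(qL)^{s-\delta}L^\kappa\ll E^{17\kappa}$. If $N<qL$, the lemma follows from the inclusion $\cO\subset\Z^s$. So let $N\ge qL$. Divide $[-N,N)^s$ into cubes of side $N/L$, and call the intersection of a cube with a residue class modulo $q$ a cell.

Let $x,x'$ lie in the same cell, and put $z=\gamma_px$ and $z'=\gamma_px'$. Then $z\equiv z'$ modulo $q$, and
$$|z-z'|_p\ll AN/L\ll A^2N_0/L,\qquad|z-z'|\ll A^2T/L .$$
By Lemma \ref{smooth}, $V_p(x)-V_p(x')\ll A^2/L$. If $V_p(x)\ne0$, then $|z|,|z'|\ll T$, and \eqref{approx} gives $e(\theta\cdot F(z))-e(\theta\cdot F(z'))\ll HA^2/L$. As $HA^2/L\le E^{-3}$, we get
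$$\Phi(x)-\Phi(x')\ll M^\delta E^{-3}.$$
Thus $|\Phi(x)|^2$ is at most twice the average of $|\Phi|^2$ over the cell of $x$, plus $O(M^{2\delta}E^{-6})$. A cell has $\gg(N/qL)^s$ points. By Proposition \ref{cell}, $\ll(N/qL)^\delta L^\kappa$ of them lie in $\cO$. Summing over the $O(N^\delta)$ points of $\cO$ in the box proves the lemma.
\end{proof}

\subsection{The mean square}
\begin{lem}\label{meansq}
If $C_0$ is large enough in terms of $d$ and $r$, then
$$N^{-s}\sum_{x\in\Z^s}|\Phi(x)|^2\ll M^{2\delta}E^{-23\kappa}.$$
\end{lem}
\begin{proof}
Fix $V\in C_c^\infty(\R^s)$ equal to $1$ on $[-1,1]^s$. Open the square, and expand $V_pV_{p'}$ as a Fourier integral. By Lemma \ref{smooth}, the left side is
$$\ll\sum_{p,p'\in\cP_0}\ \sup_\xi\Big|N^{-s}\sum_{x\in\Z^s}V(x/N)\,e\big(\theta\cdot(F(\gamma_px)-F(\gamma_{p'}x))+\xi\cdot x\big)\Big|.$$
Let $Z$ be as in Proposition \ref{sym}. Call $(p,p')$ bad if $\gamma_p\in Z\gamma_{p'}$, and good otherwise.

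For a good pair, we apply Proposition \ref{weyl} to $P_j=F_j\circ\gamma_p-F_j\circ\gamma_{p'}$. The coefficients of $P_j$ are $O((AM)^d)=O(Y^{2/3})$, so they are at most $Y$. The rank hypothesis holds with $R=\rho/20$, by the definition of $Z$ and the invariance of Birch rank under linear substitutions. Alternative (2) would give $H\le Y^CM^d\le Y^{C+1}$, because $N\ge T/M$. This contradicts $H=Y^{C+2}$. So (1) holds, and the good pairs contribute
\begin{equation}\label{good}
\ll M^{2\delta}\,Y^{-(\rho/20-r)/2^d}.
\end{equation}

Each bad pair contributes $O(1)$. By Proposition \ref{sym}, $\codim Z\ge\rho n/70$. So for each $p'$, Theorem \ref{sub} leaves $O((AM)^{n-\rho/2100})$ possibilities for $\gamma_p$. Each of these comes from $O(A^n)$ points $p$. As $A^n=E^2$, the bad pairs contribute
\begin{equation}\label{bad}
\ll M^\delta E^4M^{n-\rho/2100}=M^{2\delta}E^4M^{\kappa-\rho/2100}.
\end{equation}

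Recall that $E$ and $Y$ are powers of $M$ with positive exponents depending only on $d$ and $r$, and that $\rho\ge C_0\kappa\ge C_0$. For $C_0$ large, both \eqref{good} and \eqref{bad} are therefore $O(M^{2\delta}E^{-23\kappa})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exp}]
By the Cauchy--Schwarz inequality and Lemmas \ref{ball}, \ref{transfer} and \ref{meansq},
$$\sum_{x\in\cO}|\Phi(x)|\ll N^\delta M^\delta E^{-3}\ll A^\delta T^\delta E^{-3}\le T^\delta/E .$$
Together with \eqref{bil}, this proves the theorem.
\end{proof}

\section{Counting on level sets}\label{s:level}
\subsection{Equidistribution}
Identify $\partial\bH^n$ with the set of unit vectors on the forward light cone. Let $\nu_o$ be the Patterson--Sullivan measure of $\G$ seen from $o$. Define measures $\mu_\pm$ on $\R^s$ by
$$\mu_\pm(\psi)=\int_0^\infty\!\!\int\psi(\pm t\xi)\,t^{\delta-1}\,d\nu_o(\xi)\,dt .$$
They are $\G$-invariant, by the conformality of $\nu_o$. The following is the counting theorem of Oh and Shah in sectors \cite[\S1 and \S7]{OS}, written for test functions. Their finiteness assumption on the skinning measure holds because $\delta>1$ \cite[\S1.3]{OS}.

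\begin{thm}\label{os}
There are $c_\pm\ge0$, not both zero, such that $\mu_\infty:=c_+\mu_++c_-\mu_-$ satisfies
$$\lim_{T\to\infty}T^{-\delta}\sum_{x\in\cO}\psi(x/T)=\mu_\infty(\psi)\qquad\text{for all }\psi\in C_c(\R^s).$$
\end{thm}

A subgroup of finite index in $\G$ has the same $\delta$ and $\nu_o$, and it satisfies all our hypotheses. Let $\G(q)$ be the kernel of reduction modulo $q$. The finitely many $\G(q)$-orbits in $\cO$ are permuted transitively by $\G$. Theorem \ref{os} applies to each of them, and the limits agree because $\mu_\pm$ are $\G$-invariant. Each residue class in $\cO_q$ contains the same number of these orbits. Hence for every function $\phi$ on $(\Z/q\Z)^s$,
\begin{equation}\label{equi}
\lim_{T\to\infty}T^{-\delta}\sum_{x\in\cO}\psi(x/T)\phi(x)=\mu_\infty(\psi)\,\mu_{\rm f}(\phi).
\end{equation}

\subsection{Proof of Theorem \ref{level}}
For $a\in(\Z/q\Z)^r$ with $\gcd(a_1,\dots,a_r,q)=1$ and for $\beta\in\R^r$, put
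$$S(a/q)=\int e(a\cdot F/q)\,d\mu_{\rm f},\qquad I(\beta)=\int W\,e(\beta\cdot f)\,d\mu_\infty .$$
Let $\theta_j=a_j/q+\beta_jT^{-d_j}$, with $a,q,\beta$ fixed. Since $T^{-d_j}F_j(Tx)\to f_j(x)$ uniformly on $\supp W$, it follows from \eqref{equi} that
\begin{equation}\label{major}
T^{-\delta}S_T(\theta)\to S(a/q)I(\beta).
\end{equation}
For large $T$ we have $H_T(\theta)=q\max(1,|\beta|_\infty)$, so Theorem \ref{exp} bounds this limit. First take $\beta=0$ and a weight with $\mu_\infty(W)\ne0$, and then take $q=1$. We obtain
\begin{equation}\label{local}
S(a/q)\ll q^{-r-2},\qquad I(\beta)\ll(1+|\beta|_\infty)^{-r-2}.
\end{equation}
Therefore
$$\fS(m)=\sum_{q\ge1}\sum_aS(a/q)\,e(-a\cdot m/q),\qquad\fJ_W(y)=\int_{\R^r}I(\beta)\,e(-\beta\cdot y)\,d\beta$$
converge absolutely. By Fourier inversion, they are continuous densities for $F_*\mu_{\rm f}$ and $f_*(W\mu_\infty)$.

The sum to be evaluated equals $\int S_T(\theta)e(-\theta\cdot m)\,d\theta$ over $(\R/\Z)^r$. The set $\{H_T\le H\}$ has measure $O(H^{r+1}T^{-D})$. Fix $H_0$. By Theorem \ref{exp} and a dyadic decomposition, the set $\{H_T>H_0\}$ contributes $O(T^{\delta-D}/H_0)$.

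For large $T$, the set $\{H_T\le H_0\}$ is the disjoint union of the boxes $|\beta|_\infty\le H_0/q$ around the points $a/q$ with $q\le H_0$. Put $y_j=m_j/T^{d_j}$. By \eqref{major} and bounded convergence, this set contributes
$$T^{\delta-D}\Big(\sum_{q\le H_0}\sum_aS(a/q)e(-a\cdot m/q)\int_{|\beta|_\infty\le H_0/q}I(\beta)e(-\beta\cdot y)\,d\beta+o(1)\Big),$$
uniformly in $m$. By \eqref{local}, the sum here tends to $\fS(m)\fJ_W(y)$ as $H_0\to\infty$, uniformly in $m$ and $y$.\qed

\subsection{Positivity of the singular series}\label{s:pos}
Let $\mathcal X=\{x\ne0:Q(x)=Q(w_0)\}$. Let $\tilde\G$ be the preimage of $\G$ in $\Spin_Q(\Q)$. Its image has finite index in $\G$, because $\G$ is finitely generated and the spinor norm takes values in a group of exponent $2$. By strong approximation for Zariski dense subgroups (\cite{MVW}, \cite{We}), the closure of $\tilde\G$ in the finite adelic points of $\Spin_Q$ is compact and open. It therefore contains an open subgroup of the form $U=\prod_pU_p$.

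Let $\G'$ be the image of $\tilde\G\cap U$; it has finite index in $\G$. The closure of each $\G'$-orbit in $\cO$ is then a product
\begin{equation}\label{prod}
\Omega=\prod_p\Omega_p,
\end{equation}
where $\Omega_p$ is a $U_p$-orbit, compact and open in $\mathcal X(\Q_p)$. The invariant probability measure on $\Omega$ is the product of the $U_p$-invariant probability measures $\mu_p$. The set $\overline\cO$ is a finite union of such sets $\Omega$, and $\mu_{\rm f}$ restricts on each to a positive multiple of $\prod\mu_p$.

\begin{lem}\label{nonsing}
Let $x_0\in\mathcal X(\Q_p)$. Every neighborhood of $x_0$ contains a point $x_1$ with $F(x_1)=F(x_0)$ at which $F:\mathcal X(\Q_p)\to\Q_p^r$ is a submersion.
\end{lem}
\begin{proof}
We use Brauer's theorem in the following form (see \cite{Woo}). There is $v=v(d,r)$, independent of $p$, such that any $rd+2$ forms over $\Q_p$ of positive degrees at most $d$ in $v$ variables have a non-trivial common zero. We may assume that $C_0\ge v+r$.

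Let $\Sigma$ be the cone on which $dQ,df_1,\dots,df_r$ are linearly dependent. The locus of any one linear relation has dimension at most $s-\rho$, as one sees from its terms of top degree. Hence $\codim\Sigma\ge\rho-r\ge v$. Choose a $v$-dimensional rational subspace which meets $\Sigma$ only in $0$.

Expand $Q(x_0+ty)-Q(x_0)$ and $F_j(x_0+ty)-F_j(x_0)$ in powers of $t$. The coefficients are at most $rd+2$ forms in $y$. They have a common $p$-adic zero $y\ne0$ in our subspace. So $Q$ and $F$ are constant on the line $x_0+ty$, and $y\notin\Sigma$. Some maximal minor of the Jacobian of $(Q,f)$ is non-zero at $y$. This number is the leading coefficient, in $t$, of the corresponding minor of the Jacobian of $(Q,F)$ at $x_0+ty$. Thus $x_1=x_0+ty$ has the required property for all small $t\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lg}]
The continuous density $\fS$ vanishes off the compact set $F(\overline\cO)$. Let $m\in F(\Omega)$, with $\Omega$ as in \eqref{prod}. Apply \eqref{local} to the corresponding $\G'$-orbit. It shows that $F_*\mu_p$ has a continuous density $\fS_p=1+O(p^{-2})$ on $\Z_p^r$, and that $\fS(m)\gg\prod_p\fS_p(m_p)$. Each factor is positive, by Lemma \ref{nonsing} and the implicit function theorem. So $\fS>0$ on $F(\overline\cO)$, and by compactness it is bounded below there.

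For the second assertion, choose $W\ge0$ supported in $\{f_1>0\}$ with $\mu_\infty(W)>0$. Then $\fJ_W(y)>0$ for some $y>0$. Apply Theorem \ref{level} with $T=(m/y)^{1/d_1}$.
\end{proof}

\section{Primes}\label{s:primes}
We now prove Theorem \ref{primes}. Let $d^\times m$ be the Haar probability measure on $(\hat\Z^\times)^r$. The $q$-th term in the definition of $\mathfrak c$ is the average of $\fS$ over those $m\in\hat\Z^r$ whose coordinates are coprime to $q$. Since $\fS$ is continuous, the limit exists and
$$\mathfrak c=\int_{(\hat\Z^\times)^r}\fS(m)\,d^\times m .$$
By Theorem \ref{lg}, $\mathfrak c>0$ if and only if $F(\overline\cO)$ meets $(\hat\Z^\times)^r$. By compactness, this is the congruence condition in Theorem \ref{primes}.

\subsection{The asymptotic formula}
Consider the measure on $\R\times\hat\Z$ which gives mass $(\log X)/X$ to $(m/X,m)$ for each integer $m$ with $|m|$ prime. By the prime number theorem in arithmetic progressions, as $X\to\infty$ it converges vaguely to the product of Lebesgue measure and the Haar probability measure of $\hat\Z^\times$.

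We sum the formula of Theorem \ref{level} over all $m$ such that each $|m_j|$ is prime and $m_j\ll T^{d_j}$. There are $O(T^D/(\log T)^r)$ such $m$, and the error term is uniform. The function $\fJ_W$ is continuous and compactly supported, with integral $\mu_\infty(W)$. Hence
\begin{equation}\label{wprime}
\sum_{x\in\cO\text{ a prime point}}W(x/T)=\big(\mathfrak c\,\mu_\infty(W)+o(1)\big)\frac{T^\delta}{d_1\cdots d_r(\log T)^r}.
\end{equation}
Summing \eqref{wprime} over dyadic annuli shows that, for fixed $\e>0$ and large $T$, there are $O(\e^\delta T^\delta/(\log T)^r)$ prime points with $\|x\|\le\e T$. By the form of $\mu_\pm$, the unit sphere of any norm has $\mu_\infty$-measure zero, while the unit ball has positive measure. So we may approximate the unit ball from above and below by weights $W$. Comparing with Theorem \ref{os} gives the formula in Theorem \ref{primes}.

\subsection{Zariski density}
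Suppose that $\mathfrak c>0$, and let $P$ be an integer polynomial which does not vanish identically on $\mathcal X$. We must find a prime point at which $P\ne0$.

Choose $x^*\in\overline\cO$ with $F(x^*)\in(\hat\Z^\times)^r$. It lies in a set $\Omega$ of the form \eqref{prod}. Since $\mathcal X$ is smooth and irreducible, non-empty open subsets of $\mathcal X(\Q_2)$ are Zariski dense. So after moving the $2$-adic component of $x^*$ slightly, we may also assume that $P(x^*)\not\equiv0$ modulo some power $q$ of $2$.

Now $x^*$ lies in the closure of some $\G(q)$-orbit $\cO'\subset\cO$. The constant $\mathfrak c$ attached to $\cO'$ is therefore positive. By the asymptotic formula for $\G(q)$, the orbit $\cO'$ contains a prime point $x$. It satisfies $P(x)\equiv P(x^*)\not\equiv0\pmod q$. This completes the proof of Theorem \ref{primes}.\qed

\end{document}
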